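\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}\newcommand{\bG}{\mathbb{G}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Gsc}{G^{\rm sc}}\newcommand{\Gad}{G^{\rm ad}}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Ker}{Ker}
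\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SL}{{\rm SL}}\newcommand{\Sp}{{\rm Sp}}
\newcommand{\PSp}{{\rm PSp}}

\title{Rationality problem for algebraic groups of type $E_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We answer the rationality problem for algebraic groups of type $E_6$
in the negative, for inner and outer type and for both isogeny classes.
Non-rational groups of classical type were found by Platonov and Merkurjev.
In contrast, Alsaody, Chernousov and Pianzola, and also Thakur, proved that
$R$-equivalence is trivial on the adjoint groups of type $E_6$
which come from Albert algebras.
Let $k$ be an algebraically closed field of characteristic $0$.
First, we construct a simply connected group of inner type $E_6$ over
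$k(t_0,t_1,t_2,t_3)$ whose three central elements lie in three different
$R$-equivalence classes, and whose adjoint group has at least $27$ classes.
Second, we construct groups of outer type $E_6$ over $k(t_1,\ldots,t_5)$
with trivial Tits algebras and an $R$-equivalence class of order $2$.
None of these groups is retract rational.
Both results come from a formula for the group of $R$-equivalence classes
of certain twisted semisimple groups over complete valued fields,
in terms of a finite group and its action on cocharacter lattices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S1}

All fields in this paper have characteristic $0$.
We begin by fixing the terminology.

\begin{definition}
Let $\cG$ be a connected linear algebraic group over a field $K$.\\
(1) $\cG$ is {\it $K$-rational} if it is birational over $K$ to an affine space.
It is {\it stably $K$-rational} if $\cG\times\bA^m$ is $K$-rational for some $m$.\\
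(2) $\cG$ is {\it retract $K$-rational} if the identity map of some dense open
subset of $\cG$ factors over $K$ through an open subset of an affine space.\\
(3) {\it $R$-equivalence} on $\cG(K)$ is the equivalence relation generated by
$g(0)\sim g(\infty)$, where $g$ runs over the rational maps
$\bP^1_K\dashrightarrow\cG$ which are defined at $0$ and $\infty$.
The class $R\cG(K)$ of $1$ is a normal subgroup, and we write
$\cG(K)/R$ for the quotient.\\
(4) $\cG$ is {\it $R$-trivial} if $\cG(K^\prime)/R=1$ for every field $K^\prime\supset K$.
\end{definition}

These properties are related by
\begin{center}
$K$-rational $\Rightarrow$ stably $K$-rational $\Rightarrow$
retract $K$-rational $\Rightarrow$ $R$-trivial
\end{center}
(see Lemma \ref{lemRR} for the last arrow).
For simply connected semisimple groups, Sawant \cite{Saw26} has recently
shown that the last arrow is an equivalence.

We are concerned with the following problem
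(see Chernousov and Platonov \cite{CP98}, Voskresenskii \cite[Chapter 6]{Vos98},
Gille \cite{Gil09}).

\begin{problem}[Rationality problem for simple algebraic groups]\label{prob}
Fix a Dynkin type and an isogeny class.
Is every absolutely almost simple group of this kind, over every field,
rational $($resp. stably rational, retract rational, $R$-trivial$)$?
\end{problem}

Groups of rank at most $2$, in particular those of type $G_2$, are rational
(see \cite{Vos98}).
For the classical types there are counterexamples.

\begin{theorem}\label{thclassical}
There are groups which are not $R$-trivial in each of the following classes:\\
{\rm (i) (Platonov \cite{Pla76}, Voskresenskii \cite[Chapter 6]{Vos98})}
simply connected groups of type $A$;\\
{\rm (ii) (Merkurjev \cite{Mer96}, Gille \cite{Gil97})}
adjoint groups of type $D$;\\
{\rm (iii) (see Chernousov and Merkurjev \cite{CM01})} spinor groups.
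\end{theorem}

The proofs describe $\cG(K)/R$ by means of central simple algebras or
quadratic forms. For type $E_6$, the results known to us are positive ones.
They concern special fields or isotropic groups
(see \cite{CP98}, Garibaldi \cite{Gar07}, \cite{Gil09}),
or groups attached to Albert algebras.

\begin{theorem}[Alsaody, Chernousov and Pianzola \cite{ACP21}, Thakur \cite{Tha22}]\label{thACP}
The structure group of an Albert algebra is $R$-trivial.
Hence so is its quotient by $\bG_m$, which is an adjoint group of inner type
$E_6$ with trivial Tits algebras.
\end{theorem}

We know of no earlier example of a non-rational group of type $E_6$.
Here we show that for this type every version of Problem \ref{prob}
has a negative answer.
From now on, $k$ is an algebraically closed field of characteristic $0$.

\begin{theorem}[Main theorem 1]\label{thmain1}
Let $K=k(t_0,t_1,t_2,t_3)$.
There is a simply connected group $\cG$ of inner type $E_6$ over $K$,
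with adjoint group $\cG^{\rm ad}$, such that\\
{\rm (1)} the center $\mu_3(K)\simeq\bZ/3\bZ$ injects into $\cG(K)/R$;\\
{\rm (2)} $\cG^{\rm ad}(K)/R$ contains $(\bZ/3\bZ)^3$;\\
{\rm (3)} for the completion $\widehat{K}$ of $K$ at a suitable real valuation,
\[
\cG(\widehat{K})/R\simeq\bZ/3\bZ,\qquad
\cG^{\rm ad}(\widehat{K})/R\simeq(\bZ/3\bZ)^3.
\]
In particular, neither $\cG$ nor $\cG^{\rm ad}$ is retract $K$-rational.
\end{theorem}

\begin{theorem}[Main theorem 2]\label{thmain2}
Let $K=k(t_1,\ldots,t_5)$.
There is a simply connected group $\cG$ of outer type $E_6$ over $K$
with trivial Tits algebras, with adjoint group $\cG^{\rm ad}$, such that\\
{\rm (1)} both $\cG(K)/R$ and $\cG^{\rm ad}(K)/R$ contain an element of order $2$;\\
{\rm (2)} for the completion $\widehat{K}$ of $K$ at a suitable real valuation,
\[
\cG(\widehat{K})/R\simeq\cG^{\rm ad}(\widehat{K})/R\simeq\bZ/2\bZ.
\]
In particular, neither $\cG$ nor $\cG^{\rm ad}$ is retract $K$-rational.
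\end{theorem}

Thus the last statement of Theorem \ref{thACP} extends neither to all adjoint groups of inner
type $E_6$ nor to all adjoint groups of type $E_6$ with trivial Tits algebras.
We obtain two further consequences.

\begin{corollary}[Generic groups of type $E_6$]\label{corgen}
Let $F$ be any field of characteristic $0$ and $G_0$ be a quasi-split group of
type $E_6$ over $F$, simply connected or adjoint.
Let $V$ be a generically free representation of $G_0^{\rm ad}$.
Then the twist of $G_0$ by the generic $G_0^{\rm ad}$-torsor over
$F(V)^{G_0^{\rm ad}}$ is not $R$-trivial, and hence not retract rational.
\end{corollary}

\begin{corollary}[Failure of weak approximation]\label{corwa}
Let $\cG$ be one of the four groups in Theorems \ref{thmain1} and \ref{thmain2}.
Then $\cG(K(x))$ is not dense in $\cG(K((x)))\times\cG(K((x^{-1})))$.
\end{corollary}

The examples are twists of a split group by a finite group of automorphisms.
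We now describe a class of such twists for which $R$-equivalence can be computed.

Let $G$ be a connected semisimple group over $k$ with Lie algebra $\fg$,
and let $\Gamma$ be a finite subgroup of $\Aut(G)$.
If $\Gamma$ acts on a field $\Omega\supset k$ by $k$-automorphisms,
we always let it act on $G(\Omega)$ and on $\fg\otimes_k\Omega$ diagonally,
i.e. through both $G$ and $\Omega$.

\begin{definition}\label{defadm}
(1) A triple $(G,\Gamma,A)$ is {\it admissible} if $A$ is a central subgroup of
$\Gamma$ with $\fg^A=0$.\\
(2) Let $L/K$ be a Galois extension with group $\Gamma$, where $K\supset k$,
and let $v:L^\times\to\bR$ be a valuation which is trivial on $k$.
The pair $(L/K,v)$ is {\it adapted} to $(G,\Gamma,A)$ if $v$ is $\Gamma$-invariant
and its inertia group, i.e. the kernel of the action of $\Gamma$
on the residue field of $L$, is $A$.\\
(3) The {\it twist} of $G$ by $L/K$ is the $K$-form $\cG$ of $G$ with
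$\cG(B)=G(L\otimes_KB)^\Gamma$ for every $K$-algebra $B$.
\end{definition}

\begin{definition}[The groups $H$ and $N$]\label{defN}
Let $(G,\Gamma,A)$ be admissible, and put $H=G(k)^\Gamma$.
For $\chi\in\Hom(A,k^\times)$, let $S_\chi$ be the identity component of
$G^{\Ker\chi}$. It is a $\Gamma$-stable torus (Lemma \ref{lemS}),
so $Y_\chi=\Hom(\bG_m,S_\chi)$ is a $\Gamma$-lattice.
For $\lambda\in Y_\chi$ with stabilizer $\Gamma_\lambda\leq\Gamma$, put
\[
\varphi_\chi(\lambda)=\prod_{a\in A/\Ker\chi}(a\lambda)(\chi(a))\in S_\chi(k),\qquad
\nu_\chi(\lambda)=\prod_{\gamma\in\Gamma/A\Gamma_\lambda}\gamma(\varphi_\chi(\lambda))\in H.
\]
Let $N$ be the subgroup of $H$ generated by all the $\nu_\chi(\lambda)$.
\end{definition}

The group $H$ is finite and is contained in $\cG(K)=G(L)^\Gamma$.

\begin{theorem}[Main theorem 3]\label{thmain3}
Let $(G,\Gamma,A)$ be admissible, $(L/K,v)$ be adapted to it,
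and $\cG$ be the twist of $G$ by $L/K$.\\
{\rm (1)} Reduction at $v$ defines a homomorphism $\rho:\cG(K)\to H$
which is the identity on $H$.\\
{\rm (2)} We have $\rho(R\cG(K))=N=H\cap R\cG(K)$.
In particular, $N$ is normal in $H$, and $H/N\to\cG(K)/R$ is a split injection.\\
{\rm (3)} If $K$ is complete for $v$, then $\cG(K)/R\simeq H/N$.
\end{theorem}

Theorems \ref{thmain1} and \ref{thmain2} correspond to the data in Table $1$,
where $C_n$ is cyclic of order $n$ and $3^{3+3}$ is a special group of order $3^6$.

\begin{center}
\vspace*{2mm}
Table $1$: Admissible triples $(G,\Gamma,A)$ with $G$ of type $E_6$\vspace*{2mm}\\
\begin{tabular}{lllllll}
$\cG$ & $G$ & $\Gamma$ & $A$ & $H$ & $N$ & $H/N$\\\hline
inner & simply connected & $3^{3+3}$ & $C_3^3$ & $C_3$ & $1$ & $C_3$\\
inner & adjoint & $3^{3+3}$ & $C_3^3$ & $C_3^3$ & $1$ & $C_3^3$\\
outer & either & $C_4\times C_2^4$ & $\Gamma$ & $C_4\times C_2^3$ & $C_2^4$ & $C_2$
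\end{tabular}
\vspace*{2mm}
\end{center}

\begin{remark}
(1) The model for Theorem \ref{thmain3} is the computation of $SK_1$ for valued
division algebras, which goes back to \cite{Pla76}.
The closest case is that of totally ramified algebras
(see Hazrat and Wadsworth \cite{HW11} and Example \ref{exSL4}).\\
(2) Several ingredients of the proof have appeared elsewhere.
Torsors built from finite abelian subgroups with finite centralizer were used by
Reichstein and Youssin \cite{RY00}.
Proposition \ref{propint} is a variant of the anisotropy criterion for loop groups
of Gille and Pianzola \cite{GP13}.
The elements $\nu_\chi(\lambda)$ are norms from quasi-trivial tori, as in the
description of $R$-equivalence on tori by Colliot-Th\'el\`ene and Sansuc \cite{CTS77}.
Degenerating a rational curve to a chain is the usual way to specialize
$R$-equivalence (see Koll\'ar \cite{Kol04}).\\
(3) The finite subgroups in Table $1$ are also known.
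The group $C_3^3$ is Alekseevskii's Jordan subgroup \cite{Ale74},
and $C_4\times C_2^4$ occurs in the classification of fine gradings of
$\mathfrak{e}_6$ by Draper and Viruel \cite{DV16}.
\end{remark}

The plan of the paper is the following.
Section \ref{S2} treats the tori $S_\chi$ and shows that $N\subset R\cG(K)$.
Section \ref{S3} constructs the reduction map.
In Section \ref{S4}, we follow a rational curve through a family of Gauss
valuations and prove Theorem \ref{thmain3}.
Theorems \ref{thmain1} and \ref{thmain2} are proved in Sections \ref{S5}
and \ref{S6}, and the two corollaries in Section \ref{S7}.

\section{The tori $S_\chi$ and the group $N$: $R$-trivial elements}\label{S2}

In Sections \ref{S2}, \ref{S3} and \ref{S4}, we keep the hypotheses and the
notation of Theorem \ref{thmain3}.

We use two standard facts about an automorphism of finite order.
On a connected reductive group, the identity component of its fixed group is
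reductive (Steinberg \cite{Ste68}).
On a nonzero semisimple Lie algebra, it has a nonzero fixed vector
(Borel and Mostow \cite{BM55}).

\begin{lemma}\label{lemS}
Let $\chi\in\Hom(A,k^\times)$.\\
{\rm (1)} The group $G^A$ is finite. Hence so is $H$.\\
{\rm (2)} $S_\chi$ is a $\Gamma$-stable torus with Lie algebra $\fg^{\Ker\chi}$,
and $Y_\chi^A=0$.\\
{\rm (3)} The map $\varphi_\chi:Y_\chi\to S_\chi(k)$ is a $\Gamma$-equivariant
homomorphism, and $\varphi_\chi(b\lambda)=\varphi_\chi(\lambda)$ for $b\in A$.
Hence $\nu_\chi(\lambda)$ is well defined and lies in $H$.
\end{lemma}

\begin{proof}
(1) The Lie algebra of $G^A$ is $\fg^A=0$.

(2) Apply the first fact successively to generators of the abelian group $\Ker\chi$.
This shows that $S_\chi$ is reductive.
It is $\Gamma$-stable because $A$ is central in $\Gamma$.
The cyclic group $A/\Ker\chi$ acts on its Lie algebra $\fg^{\Ker\chi}$
without nonzero fixed vectors.
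By the second fact, the derived group of $S_\chi$ is trivial, so $S_\chi$ is a torus.
Since $Y_\chi\otimes k=\fg^{\Ker\chi}$, we get $Y_\chi^A=0$.

(3) Equivariance holds because $A$ is central.
By (2), $\sum_{a\in A/\Ker\chi}a\lambda=0$. Therefore
\begin{align}
\prod_{a\in A/\Ker\chi}(a\lambda)(\chi(a)z)=\varphi_\chi(\lambda)\label{eqphi}
\end{align}
for every nonzero element $z$ of every field containing $k$.
Taking $z=\chi(b)^{-1}$ gives $\varphi_\chi(b\lambda)=\varphi_\chi(\lambda)$.
So $\varphi_\chi(\lambda)$ is fixed by $A\Gamma_\lambda$,
and $\nu_\chi(\lambda)$ is its norm in the $\Gamma$-module $S_\chi(k)$.
\end{proof}

\begin{lemma}\label{lemN}
We have $N\subset R\cG(K)$.
\end{lemma}

\begin{proof}
Let $\lambda\in Y_\chi$, $B=A\cap\Gamma_\lambda$ and $d=[B:\Ker\chi]$.
Then $B=\Ker\chi^d$ and $\lambda\in Y_{\chi^d}$.
With $\eta=\prod_{b\in B/\Ker\chi}\chi(b)$, formula (\ref{eqphi}) for $\chi^d$ gives
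\[
\varphi_\chi(\lambda)=\prod_{a\in A/B}(a\lambda)(\chi(a)^d\eta)=\varphi_{\chi^d}(\lambda).
\]
Hence $\nu_\chi(\lambda)=\nu_{\chi^d}(\lambda)$, and we may assume that
$A\cap\Gamma_\lambda=\Ker\chi$.

Then $\chi$ extends to a character of $A\Gamma_\lambda$ which is trivial on
$\Gamma_\lambda$. Put $E=L^{\Gamma_\lambda}$.
By Hilbert's Theorem 90, there is $z\in E^\times$ with $a(z)=\chi(a)z$ for all $a\in A$.
The formula
\[
y\mapsto\prod_{\gamma\in\Gamma/\Gamma_\lambda}(\gamma\lambda)(\gamma(y))
\]
defines a homomorphism of $K$-groups $R_{E/K}(\bG_m)\to\cG$.
By (\ref{eqphi}), it sends $z$ to $\nu_\chi(\lambda)$.
The source is open in an affine space, so $\nu_\chi(\lambda)\in R\cG(K)$.
\end{proof}

\section{Reduction of invariant points: the map $\rho$}\label{S3}

The next proposition will be applied both to $L$ and to $L(x)$.
In the second case the inertia group may be smaller than $A$.

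\begin{proposition}\label{propint}
Let $A$ act on a field $\Omega\supset k$ by $k$-automorphisms.
Let $w$ be an $A$-invariant real valuation of $\Omega$ which is trivial on $k$,
with valuation ring $\cO$ and residue field $\kappa_w$.
Assume that the kernel of the action of $A$ on $\kappa_w$ is $\Ker\chi$
for some $\chi\in\Hom(A,k^\times)$. Then $G(\Omega)^A\subset G(\cO)$.
\end{proposition}

\begin{proof}
Let $g\in G(\Omega)^A$. The morphism $\Ad:G\to\SL(\fg)$ is finite.
By the valuative criterion of properness, it suffices to show that the matrix
of $\Ad(g)$ in a $k$-basis of $\fg$ has entries in $\cO$.
Let $c$ be an entry of least valuation, and suppose that $w(c)<0$.

Step 1. {\it A nilpotent eigenvector.}
Let $\mathfrak{a}$ be the image of $c^{-1}\Ad(g)(\fg\otimes\cO)$ in
$\fg\otimes\kappa_w$. It is a nonzero subspace.
It is $A$-stable, because $\Ad(g)$ commutes with $A$ and $a(c)/c\in\cO^\times$ for $a\in A$.
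For $y\in\fg\otimes\cO$, the operator $\ad(c^{-1}\Ad(g)y)$ is conjugate to $c^{-1}\ad(y)$.
Hence the non-leading coefficients of its characteristic polynomial have positive valuation.
So all elements of $\mathfrak{a}$ are nilpotent.
The finite abelian group $A$ acts $k$-linearly on $\mathfrak{a}$.
Thus there are $0\neq e\in\mathfrak{a}$ and $\mu\in\Hom(A,k^\times)$
with $a(e)=\mu(a)e$ for all $a\in A$.

Step 2. {\it An invariant element with integer eigenvalues.}
By the Jacobson--Morozov theorem, there is $y\in\fg\otimes\kappa_w$ with $[[e,y],e]=2e$.
This equation still holds if $y$ is replaced by its $\mu^{-1}$-eigencomponent for $A$.
After this replacement, $h=[e,y]$ is $A$-invariant and $[h,e]=2e$.
Since $h$ lies in the image of $\ad(e)$, Morozov's lemma shows that $e$ and $h$
belong to an $\mathfrak{sl}_2$-triple (see \cite[Chapter VIII, \S11, no.~2]{Bou75}).
Hence the eigenvalues of $\ad(h)$ are integers.

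Step 3. {\it The contradiction.}
Let $\fs=\fg^{\Ker\chi}$ be the Lie algebra of the torus $S_\chi$.
As $\Ker\chi$ acts trivially on $\kappa_w$, we have $h\in\fs\otimes\kappa_w$.
The weights of $\fs$ on $\fg$ span the dual space of $\fs$,
and they take integer values on $h$. Therefore $h\in\fs\subset\fg$.
Now $A$-invariance gives $h\in\fg^A=0$, which contradicts $[h,e]=2e\neq0$.
\end{proof}

Let $\kappa$ be the residue field of $L$.
Since $A$ acts trivially on $\kappa$ and $G^A$ is a finite $k$-group, we have
$G(\kappa)^A=G^A(\kappa)=G^A(k)$. Hence
\begin{align}
G(\kappa)^\Gamma=H.\label{eqH}
\end{align}
By Proposition \ref{propint} with $\chi=1$, every element of $\cG(K)=G(L)^\Gamma$
is integral at $v$. So reduction is a homomorphism
\[
\rho:\cG(K)\to H,
\]
and it is the identity on $H$.

\begin{lemma}\label{lemker}
If $K$ is complete for $v$, then $\Ker\rho\subset R\cG(K)$.
\end{lemma}

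\begin{proof}
The field $L$ is complete with residue characteristic $0$.
Let $\mathfrak{m}$ be the maximal ideal of its valuation ring.
The exponential series is a $\Gamma$-equivariant bijection from
$\fg\otimes\mathfrak{m}$ onto the group of integral points of $G$ which reduce to $1$.
So any $g\in\Ker\rho$ has the form $\exp(y)$ with $y$ invariant.

The group $\exp(\bQ y)\subset\cG(K)$ is commutative and divisible.
Its Zariski closure $C$ is therefore a connected commutative $K$-subgroup of $\cG$,
i.e. the product of a torus and a vector group.
Let $K^\prime/K$ be an extension of finite degree $n$ which splits the torus.
Then $g$ is the image of $\exp(y/n)$ under the norm map
$R_{K^\prime/K}(C_{K^\prime})\to C$.
The source of this map is open in an affine space. Hence $g\in R\cG(K)$.
\end{proof}

\section{Proof of Theorem \ref{thmain3} (Main theorem $3$): degeneration of rational curves}\label{S4}

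We first study equivariant rational curves on $S_\chi$ over the residue field $\kappa$.

\begin{lemma}\label{lemcurve}
Suppose that the action of $\Gamma$ on $\kappa$ is extended to a rational function
field $\kappa(\xi)$ by $\gamma(\xi)=u_\gamma\xi$ with $u_\gamma\in\kappa^\times$.
Then $\chi(a)=u_a$ defines a character $\chi\in\Hom(A,k^\times)$.
If $s\in S_\chi(\kappa(\xi))^\Gamma$ is defined at $\xi=0$ and $\xi=\infty$,
and $s(0)=1$, then $s(\infty)\in N$.
\end{lemma}

\begin{proof}
Since $A$ acts trivially on $\kappa$, the map $a\mapsto u_a$ is a homomorphism.
Its values are roots of unity, so they lie in $k$.

Let $\overline{\kappa}$ be an algebraic closure of $\kappa$.
Let $\widetilde{\Gamma}$ be the group of pairs
$(\gamma,\sigma)\in\Gamma\times\Aut(\overline{\kappa})$ such that $\sigma$ and $\gamma$
agree on $\kappa$.
It maps onto $\Gamma$ and contains $A=\{(a,1)\}$ as a central subgroup.
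It acts on $\overline{\kappa}(\xi)$ by $\sigma$ on $\overline{\kappa}$ and by
$\xi\mapsto u_\gamma\xi$.
Thus it permutes the polynomials $1-b\xi$ with $b\in\overline{\kappa}^\times$,
according to the action
\[
(\gamma,\sigma)*b=\sigma(b)u_\gamma.
\]

Because $s(0)=1$, there is a unique factorization
\[
s=\prod_{b\in\overline{\kappa}^\times}\lambda_b(1-b\xi),
\]
with $\lambda_b\in Y_\chi$ almost all zero.
By uniqueness and the invariance of $s$, we have
$\lambda_{(\gamma,\sigma)*b}=\gamma\lambda_b$.
Since $s$ is defined at $\infty$, we have $\sum_b\lambda_b=0$ and
\[
s(\infty)=\prod_b\lambda_b(-b).
\]

We compute this product orbit by orbit. Fix $b$ with $\lambda=\lambda_b\neq0$.
As $a*b=\chi(a)b$, formula (\ref{eqphi}) with $z=-b$ shows that the $A$-orbit of $b$
contributes $\varphi_\chi(\lambda)$.
In the same way, the $A$-orbit of $(\gamma,\sigma)*b$ contributes
$\gamma(\varphi_\chi(\lambda))$.
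The $A$-orbits in the $\widetilde{\Gamma}$-orbit of $b$ are indexed by the finite set
$\widetilde{\Gamma}/A\widetilde{\Gamma}_b$, where $\widetilde{\Gamma}_b$ is the stabilizer of $b$.
This stabilizer maps into $\Gamma_\lambda$, so there is an equivariant surjection
\[
\widetilde{\Gamma}/A\widetilde{\Gamma}_b\to\Gamma/A\Gamma_\lambda.
\]
All its fibers have the same cardinality $d$.
Hence the $\widetilde{\Gamma}$-orbit of $b$ contributes $\nu_\chi(\lambda)^d\in N$.
\end{proof}

\begin{proposition}\label{propcurve}
If $g\in\cG(K(x))$ is defined at $x=0$ and $x=\infty$, then
\[
\rho(g(0))^{-1}\rho(g(\infty))\in N.
\]
\end{proposition}

\begin{proof}
We regard $g$ as an element of $G(L(x))^\Gamma$, where $\Gamma$ fixes $x$.

Step 1. {\it Gauss valuations.}
For $r\in\bR$, let $v_r$ be the valuation of $L(x)$ with
\[
v_r\Big(\sum_ic_ix^i\Big)=\min_i\,(v(c_i)+ir).
\]
It is $\Gamma$-invariant. Put $\Lambda=v(L^\times)$.

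If $r\notin\bQ\Lambda$, then the residue field of $v_r$ is $\kappa$.
If $r\in\bQ\Lambda$, let $m\geq1$ be minimal with $mr\in\Lambda$,
and choose $c\in L$ with $v(c)=mr$.
Then the residue field is $\kappa(\xi)$, where the class $\xi$ of $x^m/c$ is
transcendental over $\kappa$.
We have $\gamma(\xi)=u_\gamma\xi$, where $u_\gamma$ is the class of $c/\gamma(c)$.
So the kernel of the action of $A$ on $\kappa(\xi)$ is the kernel of the character
$\chi_r:a\mapsto u_a$.

In both cases Proposition \ref{propint} applies.
Hence $g$ is integral at $v_r$ for every $r\in\bR$.
Let $\overline{g}_r$ be its reduction, which is $\Gamma$-invariant.

Step 2. {\it The reduction is piecewise constant.}
Embed $G$ as a closed subvariety of an affine space over $k$,
and write each nonzero coordinate $f\in L(x)$ of $g$ as a quotient of two polynomials.
There are $r_1>\cdots>r_n$ in $\bQ\Lambda$ such that, for all other $r$,
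each of these polynomials has a unique term of least $v_r$-value.
Let $I_0=(r_1,\infty)$, $I_1=(r_2,r_1),\ldots,I_n=(-\infty,r_n)$.

Fix $f$ and $j$. There is a monomial $c^\prime x^i$ with $i\in\bZ$ such that
\[
v_r(f-c^\prime x^i)>v_r(f)=v(c^\prime)+ir\geq0\qquad\text{for all }r\in I_j.
\]
We call it the leading monomial of $f$ on $I_j$.
If $i\neq0$, then $v(c^\prime)+ir>0$ on the open interval $I_j$, so $f$ reduces to $0$.
If $i=0$, then $f$ reduces to the class of $c^\prime$.
Hence, for $r\in I_j$, the point $\overline{g}_r$ lies in $G(\kappa)$ and
does not depend on $r$. By (\ref{eqH}), it is an element $h_j\in H$.

The leading monomial on $I_0$ (resp. $I_n$) is the first term of the expansion
of $f$ at $x=0$ (resp. $x=\infty$). Therefore
\[
h_0=\rho(g(0)),\qquad h_n=\rho(g(\infty)).
\]

Step 3. {\it The curve at a break point.}
Let $r=r_j$. We claim that $\overline{g}_r\in G(\kappa(\xi))$ is defined at
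$\xi=0$ and $\xi=\infty$, with
\[
\overline{g}_r(0)=h_{j-1},\qquad\overline{g}_r(\infty)=h_j.
\]
We check this on each nonzero coordinate $f$.
If $v_r(f)>0$, then $f$ reduces to $0$ at $r$ and at all nearby values.
Suppose that $v_r(f)=0$, and let $c^\prime x^i$ be the leading monomial of $f$ on $I_{j-1}$.
Then $v(c^\prime)+ir=0$, so $m$ divides $i$.
Moreover $i\geq0$, because $f$ is integral on $I_{j-1}$.
The first term of the expansion of the reduction of $f$ at $\xi=0$ is the class of
$c^\prime x^i$, which lies in $\kappa^\times\xi^{i/m}$.
So the value at $\xi=0$ is the class of $c^\prime$ if $i=0$, and is $0$ if $i>0$.
This is the corresponding coordinate of $h_{j-1}$.
The argument at $\xi=\infty$ is the same, with $I_j$ in place of $I_{j-1}$.

Step 4. {\it Conclusion.}
Put $\chi=\chi_r$ and $s=h_{j-1}^{-1}\overline{g}_r\in G(\kappa(\xi))^\Gamma$.
Since $\Ker\chi$ acts trivially on $\kappa(\xi)$, the point $s$ is a rational curve in
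$G^{\Ker\chi}$. As $s(0)=1$, it lies in the identity component $S_\chi$.
Lemma \ref{lemcurve} gives $h_{j-1}^{-1}h_j=s(\infty)\in N$.
Multiplying these elements for $j=1,\ldots,n$, we get $h_0^{-1}h_n\in N$.
\end{proof}

{\it Proof of Theorem \ref{thmain3}.}

Part (1) was shown in Section \ref{S3}.
By Lemma \ref{lemN}, part (1) and Proposition \ref{propcurve},
\[
N\subset H\cap R\cG(K)\subset\rho(R\cG(K))\subset N.
\]
Hence these groups coincide, and $\rho$ induces a left inverse of
$H/N\to\cG(K)/R$. This proves (2).
Since $\cG(K)=H\cdot\Ker\rho$, part (3) follows from Lemma \ref{lemker}.\qed

\begin{remark}\label{remcompl}
If $(L/K,v)$ is adapted, then so is its completion $(\widehat{L}/\widehat{K},v)$.
Indeed, $\widehat{L}/\widehat{K}$ has Galois group $\Gamma$ because $v$ is
$\Gamma$-invariant, and the residue field does not change.
The extension $L(y_1,\ldots,y_n)/K(y_1,\ldots,y_n)$ is also adapted,
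for the Gauss valuation with $v(y_i)=0$.
\end{remark}

\section{Proof of Theorem \ref{thmain1} (Main theorem $1$): inner type}\label{S5}

Let $\Gsc$ (resp. $\Gad$) be the simply connected (resp. adjoint) group of type
$E_6$ over $k$. The group $\Gad(k)$ acts faithfully on both by conjugation.

Recall that a non-abelian finite $p$-group is {\it special} if its center,
its commutator subgroup and its Frattini subgroup coincide.
We need the following known subgroup of $E_6$.

\begin{theorem}[{Alekseevskii \cite{Ale74}, see Cohen, Liebeck, Saxl and Seitz \cite[Table 1]{CLSS92}}]\label{thJordan}
The group $\Gad(k)$ contains a subgroup $A\simeq C_3^3$ whose centralizer
$\Gamma$ in $\Gad(k)$ is a special group of order $3^6$ with center $A$.
\end{theorem}

Fix such $A$ and $\Gamma$. The centralizer of $A$ is finite, so $\fg^A=0$.
Thus $(\Gsc,\Gamma,A)$ and $(\Gad,\Gamma,A)$ are admissible.

\begin{proposition}\label{propinner}
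For both triples, $N=1$.
For $\Gad$ we have $H=A$, and for $\Gsc$ the group $H$ is the center $\mu_3(k)$.
\end{proposition}

\begin{proof}
Step 1. {\it The tori $S_\chi$ are maximal.}
The group $A$ has $13$ subgroups of index $3$.
Since $\fg^A=0$, the $78$-dimensional space $\fg$ is the direct sum of their fixed spaces.
By Lemma \ref{lemS}, each of these is the Lie algebra of a torus,
so it has dimension at most $6$. As $78=13\cdot6$, each has dimension $6$.

Fix $\chi\neq1$ and $\theta\in A$ with $\chi(\theta)\neq1$.
Write $S^{\rm sc}\subset\Gsc$ and $S^{\rm ad}\subset\Gad$ for the two maximal tori $S_\chi$.
Their cocharacter lattices are the coroot lattice $Q$ and the coweight lattice $P$.
These lie in the same rational vector space, and they are dual to each other
for the invariant form in which the coroots have square length $2$.
The group $\Gamma$ normalizes the tori, so it acts on this space by isometries.

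The element $\theta$ has order $3$ and no nonzero fixed vector.
Hence $1+\theta+\theta^2=0$ and $\det(1-\theta)=27$.
Let $(S,Y)$ be $(S^{\rm sc},Q)$ or $(S^{\rm ad},P)$.
Identifying the torsion subgroup of $S(k)$ with $(Y\otimes\bQ)/Y$, we get
an isomorphism of $\Gamma$-modules
\begin{align}
S(k)^\theta\simeq(1-\theta)^{-1}Y/Y.\label{eqfix}
\end{align}
This group has order $27$ and exponent $3$.
The group $S^{\rm ad}(k)^\theta$ centralizes $\Ker\chi$ and $\theta$, so
\begin{align}
S^{\rm ad}(k)^\theta\subset\Gamma.\label{eqinG}
\end{align}

Step 2. {\it For $\gamma\in\Gamma$ and $Y=P,Q$, we have
$(1+\gamma+\gamma^2)Y\subset(1-\theta)Y$.}
Let $s\in S^{\rm ad}(k)^\theta$.
By (\ref{eqinG}), $\gamma s\gamma^{-1}=cs$ with $c\in[\Gamma,\Gamma]=A$.
Since $c$ is central in $\Gamma$,
\[
s\cdot\gamma s\gamma^{-1}\cdot\gamma^2s\gamma^{-2}=c^3s^3=1.
\]
By (\ref{eqfix}), this says that $(1+\gamma+\gamma^2)(1-\theta)^{-1}$ maps $P$ into itself.
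The same holds with $\gamma^{-1},\theta^{-1}$ in place of $\gamma,\theta$.
Taking the adjoint of the latter operator, we see that
$(1+\gamma+\gamma^2)(1-\theta)^{-1}$ also maps the dual lattice $Q$ into itself.
As $\gamma$ and $\theta$ commute, the claim follows.

Step 3. {\it $N=1$.}
For $\chi=1$ the torus $S_\chi$ is trivial, so let $\chi\neq1$ and
$0\neq\lambda\in Y=Y_\chi$.
We have $\Gamma_\lambda\neq\Gamma$ because $Y^A=0$.
Hence $\Gamma_\lambda$ lies in a maximal subgroup $\Gamma^\prime$ of $\Gamma$.
This subgroup is normal of index $3$, and it contains the Frattini subgroup $A$.
Choose $\gamma\in\Gamma\setminus\Gamma^\prime$, and put
$\lambda^\prime=\sum_\delta\delta\lambda$, where $\delta$ runs over
representatives of $\Gamma^\prime/A\Gamma_\lambda$. Then
\[
\nu_\chi(\lambda)=\varphi_\chi\big((1+\gamma+\gamma^2)\lambda^\prime\big).
\]
By Step 2, the argument of $\varphi_\chi$ lies in $(1-\theta)Y$.
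By Lemma \ref{lemS} (3), $\varphi_\chi$ is trivial on $(1-\theta)Y$.
Thus $\nu_\chi(\lambda)=1$.

Step 4. {\it The groups $H$.}
An element of $\Gad(k)$ which centralizes $\Gamma$ centralizes $A$, so it lies in $\Gamma$.
Hence $\Gad(k)^\Gamma$ is the center $A$ of $\Gamma$.

The group $\Gsc(k)^\Gamma$ contains $\mu_3(k)$ and maps into $A$.
Suppose that one of its elements $h$ maps to $\theta\neq1$,
and choose $\chi$ with $\chi(\theta)\neq1$.
By (\ref{eqinG}), $h$ commutes with the inverse image of $S^{\rm ad}(k)^\theta$
in $S^{\rm sc}(k)$, which has order $81$.
So $\theta$ fixes $81$ elements of $S^{\rm sc}(k)$. This contradicts (\ref{eqfix}).
Hence $\Gsc(k)^\Gamma=\mu_3(k)$.
\end{proof}

{\it Proof of Theorem \ref{thmain1}.}

We construct an adapted extension of $K=k(t_0,t_1,t_2,t_3)$.
By Riemann's existence theorem, there is a Galois extension $L_0/k(t_0)$ with group $\Gamma$.
Let $\chi_1,\chi_2,\chi_3$ be a basis of $\Hom(A,k^\times)$, and put
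\[
L_1=L_0(s_1,s_2,s_3),\qquad s_i^3=t_i.
\]
Then $L_1/K$ is Galois with group $\Gamma\times A$, where $(\gamma,a)$ acts by
$\gamma$ on $L_0$ and by $s_i\mapsto\chi_i(a)s_i$.
Let $v$ be the valuation of $L_1$ which is trivial on $L_0$ and takes given
$\bQ$-linearly independent real values on $s_1,s_2,s_3$.
It is invariant, its residue field is $L_0$, and its inertia group is $1\times A$.

Since $A$ is central, multiplication $\Gamma\times A\to\Gamma$ is a surjective homomorphism.
Let $L$ be the fixed field of its kernel.
Then $L/K$ is Galois with group $\Gamma$.
The inertia group of $v|_L$ is the image of $1\times A$, which is $A$.
So $(L/K,v)$ is adapted to both triples.

Let $\cG$ be the twist of $\Gsc$ by $L/K$. Then $\cG^{\rm ad}$ is the twist of $\Gad$.
Both are of inner type because $\Gamma\subset\Gad(k)$.
The statements (1), (2) and (3) follow from Theorem \ref{thmain3},
Remark \ref{remcompl} and Proposition \ref{propinner}.
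The last statement follows from Lemma \ref{lemRR}.\qed

\section{Proof of Theorem \ref{thmain2} (Main theorem $2$): outer type}\label{S6}

Let $G=\Gsc$ or $\Gad$.
We use the outer involution $\theta$ of $G$ of Cartan type EI
(see Helgason \cite[Chapter X]{Hel78}). It satisfies
\[
G^\theta=\PSp(V),\qquad\fg={\rm Sym}^2V\oplus\fp,\qquad
\fp\oplus\wedge^2V\simeq\wedge^4V.
\]
Here $V$ is a symplectic space of dimension $8$,
and $\theta$ acts by $1$ on ${\rm Sym}^2V$ and by $-1$ on $\fp$.
The fixed group is the same for $\Gsc$ and $\Gad$, because $\theta$ inverts the center
of $\Gsc$, which has odd order.

Consider the matrices
\[
X=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
Z=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
J=XZ=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
Let $\cP$ be the set of the $16$ matrices $p=p_1\otimes p_2$ with
$p_1,p_2\in\{1,X,Z,J\}$.
The set $\pm\cP$ is a group whose elements commute up to sign.
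The set $\cP$ is a basis of the algebra of $4\times4$ matrices,
and conjugation by $\pm\cP$ acts on its $16$ elements by $16$ different characters.

The skew forms $B_1=J\otimes1$ and $B_2=1\otimes J$ on $k^4$ satisfy
\begin{align}
{}^tp\,B_i\,p=\det(p_i)\,B_i\qquad(p\in\cP,\ i=1,2).\label{eqB}
\end{align}
Take $V=(k^4,B_1)\perp(k^4,B_2)$.
Let $A_0\subset\PSp(V)$ be the image of the group of all matrices
\[
y=\diag(c_1p,\,c_2p),\qquad p\in\cP,\quad c_i^2=\det(p_i).
\]
Then $A_0$ is abelian of order $32$.
We identify it with a group of inner automorphisms of $G$, and put
\[
\Gamma=A=A_0\times\langle\theta\rangle\subset\Aut(G).
\]

\begin{proposition}\label{propouter}
We have $A\simeq C_4\times C_2^4$, and $(G,A,A)$ is admissible.
Moreover $H=A_0$, and $N=\{a\in A_0\mid a^2=1\}$ has index $2$ in $H$.
\end{proposition}

\begin{proof}
Step 1. {\it The elements of $A_0$.}
Each block of $y$ has square $\pm1$, and it has trace $0$ if $p\neq1$.
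The non-identity elements of $A_0$ are of three types.

(a) $y=\pm\diag(1,-1)$, or $p=J\otimes J$. Then $y^2=1$ and $\tr y=0$.

(b) $p=1\otimes J$, $p=J\otimes1$, or $p_1,p_2\in\{X,Z\}$. Then $y^2=-1$.

(c) $\det(p_1)\neq\det(p_2)$. Then $y^2=\pm\diag(1,-1)$.

The trace of $y$ on ${\rm Sym}^2V$ is $((\tr y)^2+\tr(y^2))/2$.
Its trace on $\fp$ is the coefficient of $t^4$ minus the coefficient of $t^2$
in $\det(1+ty)$. This gives Table $2$.

\begin{center}
\vspace*{2mm}
Table $2$: The elements of $A_0$ and their traces on $\fg$\vspace*{2mm}\\
\begin{tabular}{ccccrr}
type & number & order & $\det(1+ty)$ & ${\rm Sym}^2V$ & $\fp$\\\hline
identity & $1$ & $1$ & $(1+t)^8$ & $36$ & $42$\\
(a) & $3$ & $2$ & $(1-t^2)^4$ & $4$ & $10$\\
(b) & $12$ & $2$ & $(1+t^2)^4$ & $-4$ & $2$\\
(c) & $16$ & $4$ & $(1-t^4)^2$ & $0$ & $-2$
\end{tabular}
\vspace*{2mm}
\end{center}

The orders show that $A_0\simeq C_4\times C_2^3$, so $A\simeq C_4\times C_2^4$.
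Let $\psi$ be the character of $A$ which is $-1$ exactly on the elements of order $4$.
We have
\[
\dim\fg^A=\dim({\rm Sym}^2V)^{A_0}=(36+3\cdot4-12\cdot4)/32=0.
\]
Thus the triple is admissible.

Step 2. {\it $H=A_0$.}
The group $H$ is the centralizer of $A_0$ in $\PSp(V)$.
Let $y\in\Sp(V)$ represent one of its elements.
Since $y$ commutes up to sign with $\diag(1,-1)$,
it is block diagonal or block antidiagonal.
Each nonzero block commutes up to a scalar with every $p\in\cP$,
so it lies in $k^\times\cP$.
By (\ref{eqB}), such a matrix cannot carry $B_1$ to $B_2$.
Hence $y=\diag(c_1p,c_2p^\prime)$ with $p,p^\prime\in\cP$.
The matrices $p$ and $p^\prime$ have the same commutation sign with each
element of $\cP$, so $p=p^\prime$.
Now (\ref{eqB}) gives $c_i^2=\det(p_i)$, and $y$ represents an element of $A_0$.

Step 3. {\it $N\subset\Ker\psi$.}
As $\Gamma=A$, we have $\nu_\chi=\varphi_\chi$.
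Let $h=\varphi_\chi(\lambda)\in A_0\cap S_\chi(k)$, and let $a\in A$ generate $A/\Ker\chi$.
The endomorphism $s\mapsto s\cdot a(s)^{-1}$ of the torus $S_\chi$ has finite kernel,
so it is surjective. Write $h=s\cdot a(s)^{-1}$.
Then conjugation by $s$ carries $a$ to $ha$ in $\Aut(G)$.
Hence the elements $a$ and $ha$ of $A$ have the same order.
This gives $\psi(ha)=\psi(a)$, i.e. $\psi(h)=1$.

Step 4. {\it $N$ has at least $16$ elements.}
Let $\chi$ be the character of order $2$ with $\chi|_{A_0}=\psi|_{A_0}$ and
$\chi(\theta)=-1$. The Lie algebra of $S_\chi$ is the $\psi$-eigenspace of $A_0$ in $\fp$.
By Table $2$,
\[
\dim S_\chi=(42+3\cdot10+12\cdot2+16\cdot2)/32=4.
\]
The non-trivial element of $A/\Ker\chi$ acts on $Y_\chi$ by $-1$,
so $\varphi_\chi(\lambda)=\lambda(-1)$.
Thus $N$ contains the $2$-torsion subgroup of $S_\chi(k)$, which has order $16$.
Together with Step 3, this gives $N=A_0\cap\Ker\psi$.
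\end{proof}

{\it Proof of Theorem \ref{thmain2}.}

Let $L=k(s_1,\ldots,s_5)$ with $s_1^4=t_1$ and $s_i^2=t_i$ for $2\leq i\leq5$.
Identify the Galois group of $L/K$ with $A\simeq C_4\times C_2^4$.
Let $v$ be the valuation of $L$ which is trivial on $k$ and takes given
$\bQ$-linearly independent real values on $s_1,\ldots,s_5$.
It is invariant with residue field $k$, so $(L/K,v)$ is adapted.

Let $\cG$ be the twist of $\Gsc$ by $L/K$. Then $\cG^{\rm ad}$ is the twist of $\Gad$.
These groups are of outer type because $\theta\in A$.
Their Tits algebras have exponent dividing $3$ and are split by an extension
of $2$-power degree, so they are trivial.
The statements (1) and (2) follow from Theorem \ref{thmain3},
Remark \ref{remcompl} and Proposition \ref{propouter}.
The last statement follows from Lemma \ref{lemRR}.\qed

\begin{example}[Biquaternion algebras]\label{exSL4}
The set $\cP$ also lets us compare Theorem \ref{thmain3} with a known case.
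Let $G=\SL_4$, and let $\Gamma=A\simeq C_2^4$ be the group of conjugations by
elements of $\cP$. Then $H=\mu_4(k)$.
For $\chi\neq1$, the torus $S_\chi$ has dimension $1$ and contains $-1$, and
$\varphi_\chi(\lambda)=\lambda(-1)$. Hence $N=\{\pm1\}$.
Over a complete field we get $\cG(K)/R\simeq\mu_4/\mu_2$.
This is the value of $SK_1$ for a totally ramified biquaternion algebra
(see \cite{HW11}).
\end{example}

\section{Proofs of Corollary \ref{corgen} and Corollary \ref{corwa}: generic groups and weak approximation}\label{S7}

For completeness, we include the standard lemma which was used above.

\begin{lemma}\label{lemRR}
A retract $K$-rational connected linear algebraic group $\cG$ is $R$-trivial.
\end{lemma}

\begin{proof}
Retract rationality is preserved by field extensions,
so it suffices to show that $\cG(K)/R=1$.
Let $U\subset\cG$ be a dense open subset whose identity map factors through an
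open subset $U^\prime$ of an affine space.
Any two $K$-points of $U^\prime$ lie on a line,
so all points of $U(K)$ are $R$-equivalent.
Let $g\in\cG(K)$. As $\cG(K)$ is Zariski dense in $\cG$,
there is $u\in U(K)$ with $gu\in U(K)$. Then $g=(gu)u^{-1}\in R\cG(K)$.
\end{proof}

{\it Proof of Corollary \ref{corgen}.}

Choose a dense invariant open subset $U\subset V$ which is the total space of a
$G_0^{\rm ad}$-torsor $U\to B$. The generic torsor is its fiber over $F(B)$.
Let $k$ be an algebraic closure of $F$, and let $L/K$ be as in the proof of
Theorem \ref{thmain1}.
The inclusion $\Gamma\subset G_0^{\rm ad}(k)$ turns $L/K$ into a
$G_0^{\rm ad}$-torsor $E$ over $K$.

The twist ${}^EU$ is open in the $K$-vector space ${}^EV$.
So its function field $K^\prime$ is purely transcendental over $K$.
The natural morphism ${}^EU\to B$ is dominant,
and the pullback of $U\to B$ along it is the constant torsor $E$.
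Hence $F(B)\subset K^\prime$, and the generic torsor becomes isomorphic to $E$ over $K^\prime$.
Over $K^\prime$, the generic twist of $G_0$ is therefore the twist of $\Gsc$ or $\Gad$
by $LK^\prime/K^\prime$.
By Remark \ref{remcompl}, Theorem \ref{thmain3} and Proposition \ref{propinner},
it has more than one $R$-equivalence class over $K^\prime$.\qed\\

{\it Proof of Corollary \ref{corwa}.}

Choose $g\in\cG(K)\setminus R\cG(K)$.
The pairs in $\cG(K[[x]])\times\cG(K[[x^{-1}]])$ which reduce to $(1,g)$
form a nonempty open subset of $\cG(K((x)))\times\cG(K((x^{-1})))$.
An element of $\cG(K(x))$ in this subset would be a rational curve with value $1$
at $0$ and value $g$ at $\infty$. This contradicts the choice of $g$.\qed

\end{document}
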